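\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Symm}{{\rm Symm}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\Frob}{{\rm Frob}}
\newcommand{\hgt}{{\rm ht}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\qed}{\hfill\rule{2mm}{2mm}}
\begin{document}
\title{{\bf Automorphy of $\Symm^n(\GL(2))$ over CM fields and their solvable extensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a number field obtained from a totally real field by a tower of cyclic extensions, for example any CM field or any solvable Galois extension of one. We prove that all symmetric powers of all cuspidal automorphic representations of $\GL_2(\A_K)$ are automorphic. Nothing is assumed about the level or the archimedean components, so Bianchi forms and Maass forms are included. The proof combines chains of congruences on unitary groups with a converse theorem that requires only regular algebraic twists.
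\end{abstract}

\section{Introduction}

In [Di15], Dieulefait showed that the fifth symmetric power of a level $1$ Hecke eigenform is automorphic, over $\Q$ and over every totally real field. His method was to join any two such forms by a {\it safe chain}: a sequence of congruences at each of which an Automorphy Lifting Theorem (A.L.T.) can be applied in both directions.

After further cases due to Clozel and Thorne [CT], Newton and Thorne obtained all symmetric powers of holomorphic newforms [NT1] and of Hilbert newforms of regular weight [NT2]. Over CM fields, the symmetric powers of regular algebraic representations of parallel weight are known to be {\it potentially} automorphic ([ACC+], [BCGNT]). All these arguments start from a Galois representation. For an arbitrary cuspidal representation of $\GL(2)$, the published results are those of [GJ], [KS] and [Kim], which stop at the fourth power.

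In this paper we treat arbitrary cuspidal representations and all powers. The result comes from two statements:

\noindent 1) safe chain: the tensor product of two regular algebraic conjugate self-dual cusp forms is automorphic, under mild conditions on their ranks, weights and levels.

\noindent 2) converse theorem: to prove that an Euler product of degree $N$ is automorphic, it is enough to control its twists by forms of this kind on $\GL(2N+1)$.

The Galois representations are thus attached to the twisting forms, and never to the representation that we want to lift.

Part (1) uses the good-dihedral primes of Khare and Wintenberger [KW], in the higher-dimensional form of [KLS], and the treatment of tensor products in [ADP], where one factor is a classical form of level $1$. The computation that closes the chain in [Di15] is replaced by the connectedness of a Hecke algebra. The model for this is Mazur's theorem [Maz], and its use for functoriality was proposed by Dieulefait and Pacetti [DP]. Part (2) uses integrals of the type introduced by Gelbart and Piatetski-Shapiro [GPSR]. We apply them to Poincar\'e series whose support shrinks at one place, in the spirit of Burger and Sarnak [BS]. Let us record the main results.

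Call a number field $K$ {\it accessible} if there is a tower $K_0\subset K_1\subset\dots\subset K_r=K$ with $K_0$ totally real and each $K_{i+1}/K_i$ cyclic.

\begin{teo}\label{main}
Let $K$ be accessible, let $\pi$ be any cuspidal automorphic representation of $\GL_2(\A_K)$, and let $n\geq1$. There is an isobaric automorphic representation $\Symm^n(\pi)$ of $\GL_{n+1}(\A_K)$ with the following property. At every finite place $w$ where $\pi$ is unramified, with Satake parameters $\alpha_w,\beta_w$, it is unramified with parameters $\alpha_w^n,\alpha_w^{n-1}\beta_w,\dots,\beta_w^n$.

Moreover, $\Symm^n(\pi)$ is cuspidal for all $n$, unless $\pi$ is dihedral or $\alpha_w/\beta_w$ takes only finitely many values.
\end{teo}

Theorem \ref{main} is deduced from a result on tensor products. The term {\it quasi-tempered} is defined below. Every unitary cuspidal representation of $\GL(2)$ is quasi-tempered.

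\begin{teo}\label{tensor}
Let $K$ be accessible and let $Y_1,Y_2$ be quasi-tempered isobaric representations over $K$, of any degrees. Then $Y_1\otimes Y_2$ is automorphic.
\end{teo}

\begin{cor}\label{ram}
Let $\pi$ be a unitary cuspidal representation of $\GL_2(\A_K)$. If $K$ has an accessible solvable Galois extension (for instance, if $[K:\Q]\leq4$), then $\pi$ is tempered at all unramified finite places. If $K$ is accessible, and $\pi$ has trivial central character and is not one of the exceptions in Theorem \ref{main}, then $\pi$ satisfies the Sato-Tate law.
\end{cor}

\noindent{\bf Remark}: The expected statement is Theorem \ref{main} for every number field. We do not prove this; see section 7.

\noindent{\bf Notation and definitions}: Let $Z=(Z_w)$ be a collection of semisimple conjugacy classes in $\GL_N(\mathbb{C})$, defined for almost all finite places of $K$.
\begin{enumerate}
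\item $Z$ is {\it automorphic} if it agrees almost everywhere with the Satake parameters of an isobaric representation. That representation is unique [JS]. The symbol $Y_1\otimes Y_2$ denotes the collection of tensor products of Satake parameters.
\item The {\it exponent} of $Z_w$ is the least $\theta$ such that its eigenvalues have absolute values in $[Nw^{-\theta},Nw^{\theta}]$.
\item $Z$ is {\it quasi-tempered} if there is a finite Galois extension $E/\Q$ containing $K$ such that, for every $\epsilon>0$, the exponent is at most $\epsilon$ above all primes split in $E$, outside a set of Dirichlet density zero.
\end{enumerate}
Quasi-temperedness is preserved by sums, summands, duals, tensor products, cyclic base change and cyclic induction. It forces the cuspidal constituents to be unitary, as one sees from their central characters. A unitary cuspidal $\pi$ on $\GL(2)$ is quasi-tempered because $\sum_w|\alpha_w+\beta_w|^2Nw^{-s}$ converges for $s>1$.

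\section{The proof: a general description}

The argument has five stages.

\noindent 1) For suitable regular algebraic conjugate self-dual $\Sigma,\Sigma'$ over a CM field, link $\Sigma'$ to an induced form by a safe chain. Output: $\Sigma\otimes\Sigma'$ is automorphic (section 3).

\noindent 2) Prove the converse theorem (section 4).

\noindent 3) Apply it to $Y_2\otimes\Sigma$. Its twist by $\Sigma'$ is the Rankin-Selberg product of $Y_2$ and $\Sigma\otimes\Sigma'$. Output: $Y_2\otimes\Sigma$ is automorphic.

\noindent 4) Apply it to $Y_1\otimes Y_2$. Its twist by $\Sigma$ is the Rankin-Selberg product of $Y_1$ and $Y_2\otimes\Sigma$. Output: $Y_1\otimes Y_2$ is automorphic.

\noindent 5) Pass to all accessible fields (section 5, which also contains stages 3 and 4), and extract the symmetric powers (section 6).

In sections 3 and 4, $F$ is an imaginary CM field such that
\begin{quote}
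$(*)$ $F^+\neq\Q$, the extension $F/F^+$ is unramified at all finite places, and $F$ contains no root of unity of odd prime order.
\end{quote}
A place is {\it split} if it splits in $F/F^+$. A {\it form} is a regular algebraic, conjugate self-dual, cuspidal representation $\Sigma$ of some $\GL_n(\A_F)$. Forms are tempered, and their Galois representations satisfy local-global compatibility at all places [Car]. The {\it gaps} of $\Sigma$ are the positive differences of its Hodge-Tate weights at each embedding. {\it Weight zero} means Hodge-Tate weights $0,\dots,n-1$. {\it Steinberg} means an unramified twist of the Steinberg representation.

\section{The five steps of the safe chain}

\begin{teo}\label{seed}
Let $5\leq n<n'$ be primes. Let $\Sigma,\Sigma'$ be forms over $F$ of degrees $n,n'$, ramified only at split places. Assume:
\begin{enumerate}
\item $\Sigma$ is supercuspidal at a place $w_0$ whose residual characteristic $p_0$ is larger than $n'$, unramified in $F$, and prime to the level of $\Sigma'$.
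\item $\Sigma'$ is supercuspidal at some place $w_0'$.
\item The gaps of $\Sigma$ are at least $n'$, and $\Sigma\otimes\Sigma'$ has distinct Hodge-Tate weights.
\end{enumerate}
Then $\Sigma\otimes\Sigma'$ is automorphic.
\end{teo}

We write $\rho,\rho'$ for the $\ell$-adic representations of the current pair of forms, and call the pair {\it good} if $\rho\otimes\rho'$ is automorphic. As long as $\rho\otimes\rho'$ stays irreducible, goodness is unaffected by solvable CM base change ([BLGGT], Lemma 2.2.2). Such an extension can be given prescribed completions at finitely many places ([CHT], Lemma 4.1.2). We always take it linearly disjoint from the field cut out by $\zeta_\ell$ and the residual representations at hand, and split at enough places to preserve $(*)$.

We use the following results.

\noindent(T1) ([BLGGT], Theorem 4.2.1.) Consider two congruent regular polarized $\ell$-adic representations of dimension $d$, both potentially diagonalizable above $\ell$. Suppose $\ell\geq2(d+1)$ and their reduction is irreducible over $F(\zeta_\ell)$. If one is automorphic, so is the other. Fontaine-Laffaille representations and sums of crystalline characters are potentially diagonalizable, and this property is stable under restriction and tensor product.

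\noindent(T2) ([BLGGT], Theorem 4.4.1.) Let $\Sigma$ be a form of degree $d$ with $\ell>2(d+1)$, $\rho$ potentially diagonalizable and $\bar\rho$ irreducible over $F(\zeta_\ell)$. Take a finite set of split places containing those above $\ell$ and those where $\bar\rho$ ramifies. At one place of each conjugate pair in the set choose a local lift of $\bar\rho$, regular and potentially diagonalizable if the place is above $\ell$. Then there is a form with reduction $\bar\rho$, unramified outside the set, whose local representations lie on the components of the chosen lifts. It has their weights and inertial types, and it is Steinberg where they are.

\noindent(T3) ([BLGGT], Proposition 5.3.2.) If $\Sigma$ is square-integrable at a finite place, then $\bar\rho$ is irreducible over $F(\zeta_\ell)$ for a set of $\ell$ of density one.

\noindent(T4) ([KLS], Theorem 2.2; [ADP], section 2.) Given $n$, the following holds for all large $d$ and all large primes $t\neq\ell$. Let $\Gamma\subset\GL_n(\bar\F_\ell)$ be finite, and suppose that the intersection of its normal subgroups of index at most $d$ contains $\Z/t\rtimes\Z/n$, with faithful action. Then $\Gamma$ has a normal subgroup of index prime to $\ell$ which is a quasi-simple classical group in its natural representation, of order divisible by $t$. If the fields of definition of two such classical groups are large, a group containing their tensor product as a normal subgroup of index prime to $\ell$ is adequate. Also, an irreducible subgroup of $\GL_m(\bar\F_\ell)$ is adequate if $\ell\geq2(m+1)$.

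\noindent(T5) ([LLHLM], Theorem 7.3.2.) There is a non-zero $P\in\Z[X_0,\dots,X_{n'-1}]$ with the following property. Let $q$ be a large prime and let $\theta=\omega_{n'}^{\sum\mu_iq^i}$ be a tame character of niveau $n'$, with $0\leq\mu_i<q$ and $P(\mu)\not\equiv0\pmod q$. For semisimple $\bar r:G_{\Q_q}\to\GL_{n'}(\F)$, the potentially crystalline lifting ring over $W(\F)$ of weight zero and type $\bigoplus_i\theta^{q^i}$ is zero or a domain.

We also need a minimal A.L.T. in every characteristic.

\begin{prop}\label{minimal}
Let $r_1$ be the $\ell$-adic representation of a form of odd degree. Let $r_2$ be a finitely ramified conjugate self-dual representation with the same multiplier and the same reduction. Suppose that $\bar r_1(G_{F(\zeta_\ell)})$ is adequate, and that at each finite place $r_1,r_2$ lie on a common component of the lifting ring (above $\ell$, of a potentially semistable lifting ring of fixed weights). Then $r_2$ is automorphic.
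\end{prop}
Proof: For odd $\ell$ this is [ADP], Theorem 3.6. For every $\ell$, including $2$, it is [Th], Theorem 5.1 in the potentially crystalline case.

The passage from the crystalline to the semistable case is independent of $\ell$. After a base change, both representations are semistable above $\ell$. In the patching argument of [Th], take Iwahori level and the semistable lifting ring at these places. This ring is flat and equidimensional, of the same dimension as the crystalline one [Kis]. The representation with values in the Hecke algebra factors through it [Car]. The choice of Taylor-Wiles data and the dimension count use nothing else about these places. Hence the support of the patched module is again a union of components of a power series ring over the completed tensor product of the local rings. It contains the point given by $r_1$. Since the local Weil-Deligne representations of $r_1$ are generic, this point lies on only one component ([All], Theorem D, and [BLGGT], Lemma 1.3.2). That component contains $r_2$. \qed

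\begin{lemma}\label{irr}
Let $\ell>n'$. Let $V,V'$ be irreducible $\bar\F_\ell$-representations of a finite group, of dimensions $n,n'$. If some element acts trivially on $V'$ and is not scalar on $V$, then $V\otimes V'$ is irreducible.
\end{lemma}
Proof: Let $\Gamma_0$ be the kernel of $V'$. If $V|_{\Gamma_0}$ is irreducible we are done. Otherwise it is a sum of $n$ distinct characters, and $V=\Ind_H\chi$ with $\Gamma_0\subset H$ and $H$ of index $n$. By Clifford theory it suffices to see that $V'$ is irreducible on the core of $H$. The index of the core divides $n!$, so it is prime to $n'\ell$. Therefore $V'$ cannot restrict to $n'$ distinct characters. It cannot restrict to scalars either, since it would then be a projective representation of a group of order prime to $\ell$, and its dimension would divide that order. \qed

Call $\ell>2(nn'+1)$ {\it comfortable} if it splits in $F$, all forms under consideration are Fontaine-Laffaille above $\ell$ and residually irreducible over $F(\zeta_\ell)$, and $\bar\rho(I_{w_0})$ is not scalar. By (T3), almost all split primes, in the sense of density, are comfortable. In Steps 1 to 3 the prime $p_0$ splits in every base change, $\Sigma$ keeps its type at $w_0$, and $\Sigma'$ stays unramified there. By Lemma \ref{irr} and (T1), modifying a pair through (T2) at a comfortable prime does not affect its goodness.

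\subsection{Step 1}
We pass to weight zero and introduce the base case. Take a comfortable prime, and a base change split at $w_0'$ after which $\bar\rho'$ and the cyclotomic character are residually trivial above this prime. By (T2) we can replace $\Sigma'$ by a form $\Sigma'_1$ of weight zero, still supercuspidal above $w'_0$. The tensor product is regular because the gaps of $\Sigma$ are at least $n'$.

Let $M/F$ be a cyclic CM extension of degree $n'$, split above $p_0$ and inert at some split place. Choose a conjugate self-dual algebraic character $\chi$ of $M$, unramified above $p_0$, such that $\Sigma'_0=\Ind_M^F\chi$ has weight zero and is supercuspidal at the inert place ([BLGGT], Lemma A.2.5). The pair $(\Sigma,\Sigma'_0)$ is good, since its tensor product is $\Ind_M^F(\Sigma_M\otimes\chi)$ [AC].

\subsection{Step 2}
We make both $\Sigma'_a$ Steinberg above all small primes and all ramified primes.

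\begin{lemma}\label{abelian}
Let $T_0,Q$ be disjoint finite sets of primes and let $h\geq1$. There are arbitrarily large primes $p_1,p_2$ and a real abelian field $A$, ramified only at $p_1,p_2$, in which the primes of $Q$ split and those of $T_0\cup\{p_1,p_2\}$ have residue degree divisible by $h$.
\end{lemma}
Proof: For $p\equiv1\pmod{4h}$ let $A(p)\subset\Q(\zeta_p)$ have degree $2h$. Over $\Q^{ab}$, the $2h$-th roots of distinct primes generate independent cyclic extensions of degree $h$. By Chebotarev there is a $p_1$ such that in $A(p_1)$ the primes of $Q$ split and those of $T_0$ have residue degree $h$. Choose $p_2$ in the same way, with $\{p_1\}$ in place of $T_0$. We can also require its Frobenius in $A(p_1)$ to be the square of a generator, since this element fixes $\sqrt{p_1}$. Take $A=A(p_1)A(p_2)$. \qed

Take a new comfortable prime $\ell$, and a base change split above $\ell$ after which $\bar\rho'_0,\bar\rho'_1$ are unramified outside $\ell$. Let $T_0$ consist of the primes up to $n'$ and those ramified in the new field. Apply Lemma \ref{abelian} with $\ell,p_0\in Q$ and $h$ sufficiently divisible. Replace $F$ by $FA$ and put $T=T_0\cup\{p_1,p_2\}$.

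All places above $T$ are now split, and $\bar\rho'_0$, $\bar\rho'_1$ and the mod $\ell$ cyclotomic character are trivial there. The same holds for $\bar\rho$ above $p_1$. At such a place the trivial representation has a Steinberg lift. By (T2) we may therefore assume:
\begin{quote}
$T$ contains all primes up to $n'$ and all primes ramified in $F$. The forms $\Sigma'_0,\Sigma'_1$ have weight zero, are Steinberg above $T$, and are unramified elsewhere. The form $\Sigma$ is Steinberg above $p_1$.
\end{quote}
The field $F$ is fixed from now on.

\subsection{Step 3}
We introduce good-dihedral primes. Fix $d\geq n'$ large enough for (T4) in degrees $n$ and $n'$. Let $R$ be a finite set of primes containing those ramified in $F$, and all primes up to a large bound depending on $n,n'$ and the weights. A form of degree $m\in\{n,n'\}$ is {\it protected} if it is unramified outside $R$ and two conjugate pairs of places $\fq_i,\fq_i^c$, above primes $q_1,q_2\notin R$, where:
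\begin{itemize}
\item inertia at $\fq_i$ acts by $\bigoplus_j\theta_i^{q_i^j}$, with $\theta_i$ tame of prime order $t_i$, and $q_i$ of order $m$ modulo $t_i$;
\item $t_1,t_2,q_1,q_2$ are distinct, and $t_1,t_2\notin R$ are large in terms of $d,n,n'$;
\item $q_1$ splits completely in all extensions of $F$ of degree at most $d$ unramified outside $R$, and $q_2$ in all those unramified outside $R\cup\{q_1\}$.
\end{itemize}

\begin{lemma}\label{protected}
Let $r$ be an $\ell$-adic representation of a protected form, with $\ell$ arbitrary. Then $\bar r$ is irreducible over $F(\zeta_\ell)$. If $\ell\leq2(nn'+1)$, its image has a normal quasi-simple classical subgroup over a large field, of index prime to $\ell$.
\end{lemma}
Proof: If $\ell\neq t_i,q_i$, then $\bar r$ is irreducible locally at $\fq_i$. So $\bar r$ is irreducible. If it becomes reducible over $F(\zeta_\ell)$, it is induced from the subextension $M$ of degree $m$.

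If $\ell\in R$ then $\fq_1$ splits in $M$, and if $\ell=q_1$ then $\fq_2$ does. If $\ell=q_2$ then $\fq_1$ splits in $M$, because $q_1$ is an $m$-th power modulo $q_2$. In each case this contradicts local irreducibility.

For the remaining $\ell$, the extension $M$ is totally ramified above $\ell$. Hence two characters of tame inertia in $\bar r$ have a ratio of order exactly $m$. By Fontaine-Laffaille theory this ratio is $\omega_f^{\sum b_j\ell^j}$ with $m|b_j|<(\ell-1)/2$. Its $m$-th power is trivial only if all $b_j$ vanish, a contradiction.

Finally let $\ell\leq2(nn'+1)$. A quotient of the image of order at most $d$ is unramified at the $\fq_i$, since $t_i>d$. So it kills the decomposition group at $\fq_1$, whose image is $\Z/t_1\rtimes\Z/m$ up to scalars. Enlarge the image by sufficiently many scalars and apply (T4). \qed

To protect a form, fix a place $w$ above $p_1$. Let $E/\Q$ be the Galois extension in which $q_i$ has to split. Choose a large comfortable prime $t_i$ modulo which the order of $Nw$ is divisible by $m[E:\Q]$. These primes have positive density, by Kummer theory. Some power of a Frobenius at $w$ is trivial on $E$ and has cyclotomic character $g$ of order $m$ modulo $t_i$. Since the form is Steinberg at $w$, this power has residual eigenvalues proportional to $1,g,\dots,g^{m-1}$. Choose $\fq_i$ with this Frobenius. The residual representation at $\fq_i$ is then induced from an unramified character, so it has a lift of any of the required types. Now apply (T2), first for $i=1$ and then for $i=2$. The construction applies simultaneously to several forms that are Steinberg at $w$.

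We proceed in the following order.

(a) Protect $\Sigma$. It will not change again.

(b) Fix a split place $\fp$ outside all levels, above a prime $p$. There are finitely many algebraic numbers $\lambda$ of degree at most $n'$ over $F$, with $p\lambda$ integral and all conjugates of absolute value $1$. Choose a new prime $q_0$ that splits in the field they generate over $F$, and has trivial Frobenius on $\bar\rho'_0,\bar\rho'_1,\zeta_\ell$ for some comfortable $\ell$. By (T2), make both $\Sigma'_a$ Steinberg above $q_0$, and add $q_0$ to $T$.

(c) Protect $\Sigma'_0$ and $\Sigma'_1$ with the same data $\fq'_i,t'_i,\theta'_i$. Take $q'_i$ prime to $p$ and to the level of $\Sigma$, and unramified in the field of rationality of $\Sigma$.

In (c) we also arrange that (T5) applies to $\theta'_i$. Drop the indices, write $\theta=\omega_{n'}^{a(q^{n'}-1)/t}$, and let $0<a_j<t$ be congruent to $ag^{-j}$ modulo $t$. The digits of the exponent are
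$$\mu_j=(qa_{j+1}-a_j)/t\equiv-a_j/t\pmod q .$$
As $t\to\infty$, the points $(a_j/t)_j$, with $a$ varying, equidistribute in the subtorus $\sum x_j=0$ of $(\R/\Z)^{n'}$. Indeed, a fixed integer polynomial that is not a multiple of the $n'$-th cyclotomic polynomial does not vanish at $g^{-1}$ modulo a large $t$. So for large $t$ there are $a$ and $b\in\Z$ with $P((b-a_j/t)_j)\neq0$. For large $q$ we get $P((\mu_j+b)_j)\not\equiv0\pmod q$. Adding $b$ to all digits is a twist by a character of $G_{\Q_q}$, which does not change the lifting rings.

Let $\mathcal{S}$ be the finite set of weight zero forms of degree $n'$ that are Steinberg above $T$, have the chosen types at $\fq'_1,\fq'_2$, and are unramified elsewhere. It contains $\Sigma'_0$ and $\Sigma'_1$. We call an element of $\mathcal{S}$ good if it makes a good pair with $\Sigma$.

\subsection{Step 4}
We show that every congruence inside $\mathcal{S}$ is safe: if two elements are congruent in any characteristic $\ell$ and one is good, then so is the other. Let $\rho',\rho''$ be their representations, the first being the good one.

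The image of $\bar\rho\otimes\bar\rho'$ over $F(\zeta_\ell)$ is adequate. Indeed, inertia at one of the places $\fq_i$ of $\Sigma$ is trivial in $\bar\rho'$ and not scalar in $\bar\rho$. For $\ell>2(nn'+1)$ we conclude by Lemmas \ref{protected} and \ref{irr}. For smaller $\ell$, the kernel of $\bar\rho'$ maps onto a non-scalar normal subgroup of the image of $\bar\rho$, which must contain the classical subgroup. So the joint image contains the product of the two classical groups, and (T4) applies.

Call two local representations {\it linked} if, up to isomorphism over $\bar\Q_\ell$, they belong to one family over an irreducible affinoid. Above $\ell$ we ask that the members have fixed weights and become semistable over a fixed extension. (Compare the potential connectedness of [Di26].) Conjugating by a large affinoid in $\GL_{n'}$, we may assume that the family contains any two given lattices. On an open subgroup of the Galois group the family is residually trivial, so it maps into one component of the lifting ring. Linkage is preserved by tensoring with $\rho$, and we can include unramified twists in the family. By a solvable base change and Proposition \ref{minimal}, it is enough to link $\rho'$ and $\rho''$ at each place $w$.

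(i) Suppose $w\nmid\ell$. The two representations are both unramified, or are unramified twists of each other.

(ii) Suppose $w\mid\ell$ and $\ell\in T$. After an unramified twist, both have the same $(\varphi,N)$-module, with $N$ of maximal rank. In weight zero, admissibility says exactly that each Hodge flag is opposite to the flag $(\ker N^j)$. These filtrations form an affine space. Join our two filtrations by a line, with coordinate $X$. The resulting filtered module over the polynomial ring in $X$ is a union of finite-dimensional admissible modules: bound the degree of the coordinate along $\ker N^j/\ker N^{j-1}$ by $D-j$, and let $D$ grow. Applying $V_{st}$ gives a polynomial family of semistable representations containing both.

(iii) Suppose $w\mid\ell$, $\ell\notin T$, and $w$ is not one of the $\fq'_i$ or their conjugates. Both representations are Fontaine-Laffaille with the same reduction, and the lifting ring is formally smooth ([CHT], section 2.4.1).

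(iv) Suppose $w=\fq'_i$ and $\ell=q'_i$. Choose local lattices with semisimple reduction. By (T5), the geometric components of the lifting ring are conjugate under the inertia group of $\bar\Q_\ell/\Q_\ell$, acting on coefficients. So some conjugate of $\rho'$ under this group is linked to $\rho''$ at $w$. This conjugation fixes $\Sigma$, the types and $\bar\rho'$. Hence the conjugate comes from a good element of $\mathcal{S}$, and we use it in place of $\rho'$.

\subsection{Step 5}
It remains to prove that $\mathcal{S}$ is connected by congruences. Since $n'$ is odd, there is a unitary group $G'$ over $F^+$ in $n'$ variables that is compact at infinity, is the unit group of a division algebra at each place above $T$, and is unramified elsewhere. Let $U$ be a maximal compact subgroup of $G'(\A_f)$, hyperspecial outside $T$. Let $\Lambda$ be the cuspidal representation of $\GL_{n'}(\F_{q'_1})\times\GL_{n'}(\F_{q'_2})$ given by our types, viewed as a representation of $U$. We realize it as a lattice over the integers of a large CM field, with a totally positive invariant Hermitian form. Put
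$$\mathcal{M}=\{f:G'(F^+)\backslash G'(\A_f)\to\Lambda\ :\ f(xu)=u^{-1}f(x)\}.$$
The Hecke eigensystems in $\mathcal{M}$ are those of $\mathcal{S}$ ([CHT], section 3.3). By Step 4, no maximal ideal of the integral Hecke algebra belongs to both a good and a bad eigensystem. So the projector $e$ onto the good ones preserves $\mathcal{M}$. It is self-adjoint, and it is non-zero by Step 1. We show that $e=1$.

With the trace form, $\mathcal{M}$ is a positive definite $\Z$-lattice. It is the orthogonal sum of the pieces supported on single double cosets. By Eichler's theorem [Eic], such a lattice has a unique decomposition into indecomposable orthogonal summands. Hence any two integral orthogonal projectors commute. It follows that $(ef)(x)=e(x)f(x)$ for idempotents $e(x)$.

Write the first Hecke operator at $\fp$ as $f\mapsto\sum_if(xg_i)$. Suppose $\gamma\in G'(F^+)$ carries $xg_iU$ to $xg_jU$. Its eigenvalues are among the numbers $\lambda$ of Step 3(b). So the field $F(\gamma)$ splits above $q_0$. Its completion there embeds in a division algebra, hence $\gamma$ is central. Its determinant is a unit, so $\gamma\in U$ and $i=j$. In the same way all stabilizers are central, and they act trivially on $\Lambda$. Thus the values $f(xg_i)$ can be prescribed independently. Since $e$ commutes with the Hecke operator, $e(xg_i)=e(x)$.

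The function $x\mapsto e(x)$ is therefore right invariant under $G'(F^+_\fp)$. By strong approximation it is invariant under the finite adelic points of the derived group. In particular $e(x)$ commutes with $\SL_{n'}(\F_{q'_1})\times\SL_{n'}(\F_{q'_2})$, which acts irreducibly on $\Lambda$ because the types have no self-twists. So $e$ is multiplication by a scalar function $\sum_\chi c_\chi\,\chi(\det x)$. By Lemma \ref{protected} no element of $\mathcal{S}$ has a self-twist, so the twists of an eigenform by the different $\chi$ are linearly independent. Applying $e$ to a good eigenform gives $c_\chi=0$ for $\chi\neq1$, and $e=1$.

Thus $\Sigma'_1$ is good, and Theorem \ref{seed} is proved.

\section{A converse theorem with regular algebraic twists}

Put $k=F^+$, $\A=\A_k$, and fix a non-trivial additive character $\psi$ of $\A_F/F$ coming from $k$. Let $V=L\oplus Fe\oplus\bar L$ be a Hermitian space, where $L=F^N$ and $\bar L$ are isotropic and in duality, and $e$ is a unit vector orthogonal to both. Let $G=U(V)$.

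Let $S$ be a finite set of finite places of $k$. It contains the places above $2$, those where $\psi$ ramifies, and a split place $w_0$, at which we fix a supercuspidal representation. Let $\Pi=(\Pi_w)$ be a collection of classes in $\GL_N(\mathbb{C})$ with bounded exponents, defined at the finite places of $F$ not above $S$. Let $v\notin S$ be a split place above which the exponents are less than $1/2$.

For a generic discrete series $\sigma_\infty$ of $G(k_\infty)$, let $\mathcal{F}(\sigma_\infty)$ be the set of generic cuspidal representations $\sigma$ of $G(\A)$ with archimedean component $\sigma_\infty$, equal at $w_0$ to an unramified twist of the fixed supercuspidal, and spherical at all finite places other than $v$ and $w_0$. Each such $\sigma$ has a base change $\Sigma$, compatible at split and unramified places ([Lab], Corollaire 5.3). It is a form of degree $2N+1$, whose weights depend only on $\sigma_\infty$. Write $L(s)$ and $\tilde L(s)$ for the Euler products of $\Sigma\otimes\Pi$ and its dual over the finite places outside $S\cup\{v\}$.

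\begin{teo}\label{converse}
There is a $g_0$ with the following property. Suppose that for one $\sigma_\infty$ with gaps at least $g_0$ there are an idele $z_0$ supported above $S$ and non-zero entire functions $e_1,e_2$ such that, for all $\sigma\in\mathcal{F}(\sigma_\infty)$, the functions $L,\tilde L$ are entire and
$$e_1(s)L(s)=e_2(s)\,\omega_\Sigma(z_0)\,\gamma(s,\Sigma_v\times\Pi_v,\psi_v)\,\tilde L(1-s).$$
Suppose also that these four functions grow at most exponentially in vertical strips. Then $\Pi$ is automorphic.
\end{teo}

Summed over the family, each side of the functional equation becomes a distribution on $G$ supported on a countable union of proper subvarieties. The idea is to separate these subvarieties at $v$.

We use adelic heights $\|\cdot\|$ and a large real number $c$, which is fixed in Step 4. Constants called $C,C_1,C_2$ do not depend on $c$ or on $\sigma_\infty$. Implied constants may depend on all fixed data. Given $c$, we choose $g_0$ so that the matrix coefficients of $\sigma_\infty$ and their derivatives are $O(\|g\|^{-\kappa})$, with $\kappa$ large compared with $c$ [TV].

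\subsection{Step 1}
We set up the integrals. Let $H=U(e^\perp)$, and let $P=MU$ be the stabilizer of $L$ in $H$. Write $m(a)\in M$ for the element acting on $L$ by $a\in\GL_N$. Let $Q$ be the stabilizer of $L$ in $G$, and $Q^1$ the subgroup acting trivially on $L^\perp/L$. For $x\in L$ let $u(x)\in Q^1$ be the standard unipotent element with $u(x)e=e+x$. It satisfies $m(a)u(x)m(a)^{-1}=u(ax)$. Let $N_G\supset N_H$ be the standard maximal unipotent subgroups, and $N_0$ that of $\GL_N$. Put $y_0=(0,\dots,0,1)$. The generic character of $N_G$ sends $u(x)$ to $\psi(y_0x)$.

View $\Pi_w$ as an unramified principal series. At $S$ and at infinity, {\it define} $\Pi_w$ to be the principal series induced from the trivial character. Let $\Pi^*$ be the conjugate dual of $\Pi$. A section is a function $\xi_s(h,b)$, lying in the $\psi^{-1}$-Whittaker model of $\Pi$ as a function of $b$, with
$$\xi_s(u\,m(a)h,b)=|\det a|^{s+(N-1)/2}\xi_s(h,ba)\qquad(u\in U).$$
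For a Whittaker function $W$ on $G$ put $\Psi(W,\xi_s)=\int_{N_H\backslash H}W(h)\xi_s(h,1)\,dh$. We need two facts ([BAS], [CW]).
\begin{itemize}
\item For unramified data, $\Psi=L(s,\Sigma_w\times\Pi_w)/L(2s,\Pi_w,{\rm As})$.
\item At the split place $v$, let $\xi^*_{1-s}$ be the section for $\Pi^*_v$ obtained from $\xi_s$ by the normalized intertwining operator. Then
$$\Psi(W,\xi^*_{1-s})=\epsilon(s)\,\gamma(s,\Sigma_v\times\Pi_v,\psi_v)\,\Psi(W,\xi_s),$$
where $\epsilon(s)$ is a monomial that depends on $\sigma_v$ only through $\omega_{\sigma_v}(-1)$.
\end{itemize}
This sign is constant in our family, because $\omega_\sigma(-1)=1$. Since $\sigma_v$ is tempered, the Iwasawa decomposition shows that the local integrals at $v$ converge absolutely when ${\rm Re}\,s$ exceeds the exponent of $\Pi_v$. In particular they converge for ${\rm Re}\,s\geq1/2$.

We now fix sections $\xi_s,\xi^*_s$ for $\Pi,\Pi^*$, and test functions $\Phi_w$ on $G(k_w)$ for $w\neq v$. Outside $S\cup\{v\}\cup\infty$ everything is spherical.

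{\it At $v$.} Take $\xi^*_{1-s}$ compactly supported in the open cell. Thus it vanishes at $h$ unless $h^{-1}L$ lies in a compact set $\mathcal{C}$ of isotropic spaces transverse to $L$. The value $\xi_s(1,1)$ is, up to a rational factor, the integral of $\xi^*_{1-s}$ over this cell, so we can make it not identically zero. Clearing denominators, we assume that both sections are polynomials in $q^{\pm s}$, where $q=Nv$. Let $K'\subset H(\OO_{k_v})$ be a compact open subgroup that fixes them and preserves $\mathcal{C}$.

{\it At $w\in S$.} Let $\Phi_w^0$ be the characteristic function of a hyperspecial subgroup if $w\neq w_0$. At $w_0$ let it be a matrix coefficient of the fixed supercuspidal, cut off to $|\det|=1$. We can assume $\int_{N_G}\Phi^0_w\psi^{-1}\neq0$. Take $\xi_s(1,\cdot)$ supported, on the mirabolic subgroup, in a small neighbourhood of $N_0$. Average the right translates of $\Phi^0_w$ by $u(x)$ against a function whose Fourier transform is supported near $y_0$, and call the result $\Phi_w$. Finally take $\xi_s$ supported very near $P$, and $\xi^*_s=\xi_s$. After scaling, the following holds: if $W$ has the level of $\Phi_w^0$, then the local integral of the same average of $W$ is $W(1)$.

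{\it At infinity.} Let $\xi_s=\xi_s^*$ be a standard $K$-finite section and $\Phi_\infty$ a $K$-finite matrix coefficient of $\sigma_\infty$. The functions $W_\infty(g)=\int_{N_G}\Phi_\infty(ng)\psi^{-1}(n)\,dn$ so obtained are all the $K$-finite Whittaker functions of $\sigma_\infty$ ([Wal], Chapter 15). The integral $a_\infty(s)=\Psi(W_\infty,\xi_s)$ is holomorphic and bounded for $|{\rm Re}\,s|\leq c$. We choose the data so that it is not identically zero. This is possible by the localization just used at $S$, since the Kirillov model contains all compactly supported smooth functions [JS] and $K$-finite data are dense. Lastly, we replace $\Phi_\infty$ by $\int\Phi_\infty(u(x)\,\cdot)\,f(x)\,dx$, where the Fourier transform of $f$ is smooth, compactly supported, and equal to $1$ near $\pm y_0$. This changes neither $W_\infty$ nor the rate of decay.

Let $\Phi_v\in C_c^\infty(G(k_v))$ be arbitrary, and let $\Phi$ be any left translate of $\otimes_w\Phi_w$. The Poincar\'e series $\varphi(g)=\sum_{\gamma\in G(k)}\Phi(\gamma g)$ is a cusp form. Its Whittaker function $W_\varphi$ is a finite sum of contributions from $\mathcal{F}(\sigma_\infty)$. Put
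$$Z(s)=L^{S,v}(2s,\Pi,{\rm As})\,\Psi(W_\varphi,\xi_s).$$
Define $Z^*(s)$ in the same way from $\Pi^*$, $\xi^*$ and the translate of $\Phi$ by the central element $z_0/\bar z_0$. Put
$$\alpha(s)=e^{s^2}e_1(s)a_\infty(1-s),\qquad\alpha^*(s)=e^{s^2}e_2(s)a_\infty(s)/\epsilon(s).$$
The hypothesis gives $\alpha(s)Z(s)=\alpha^*(s)Z^*(1-s)$ for $1-c\leq{\rm Re}\,s\leq c$. The left side is holomorphic for ${\rm Re}\,s\geq1/2$, and the right side for ${\rm Re}\,s\leq1/2$. Moving the contour, we obtain for every $\eta>0$
\begin{equation}\label{basic}
\int_{(c)}\alpha(s)Z(s)\eta^s\,ds=\int_{(1-c)}\alpha^*(s)Z^*(1-s)\eta^s\,ds .
\end{equation}

\subsection{Step 2}
We unfold both sides. For a row vector $y\in F^N-\{0\}$ put
$$U_{y,s}(h)=\sum_{\gamma\in N_0(F)\backslash\GL_N(F),\ y_0\gamma=y}\xi_s(h,\gamma),$$
$$T_s(\Phi)=\int_{H(\A)}\sum_yU_{y,s}(h)\int_{\A_F^N}\Phi(u(x)h)\psi(-yx)\,dx\,dh .$$
We have $W_\varphi(g)=\sum_{\gamma\in G(k)/N_G(k)}\int_{N_G(\A)}\Phi(\gamma ng)\psi^{-1}(n)\,dn$. Summing first over $Q^1(k)/N_G(k)$ gives
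\begin{equation}\label{unfold}
\Psi(W_\varphi,\xi_s)=\sum_{\gamma\in G(k)/Q^1(k)}T_s(\Phi(\gamma\,\cdot)).
\end{equation}
The term $\gamma$ involves only those $g$ for which $ge$ lies in the affine space $\gamma(e+L)$.

For a rational isotropic $N$-space $L'$ and $g\in G(\A)$, let $\hgt_g(L')$ be the adelic norm of $g^{-1}\omega'$, where $\omega'$ spans $\bigwedge^NL'$. Put $\hgt=\hgt_1$. Suppose that $\Phi(g)=(\otimes\Phi_w)(m(a)^{-1}g)$ with $\|a\|\leq X$. Suppose also that $|\Phi_v|\leq1$, and that both the heights on the support of $\Phi_v$ and its level are at most $X$. We claim that, for ${\rm Re}\,s=c$, the terms of (\ref{unfold}) with $\gamma L=L'$ contribute
\begin{equation}\label{bound}
\ll(X\,\hgt(L'))^C\ \sup_{g'}\ \|g'_\infty\|^{C-\kappa}\,\hgt_{m(a)g'}(L')^{-c},
\end{equation}
where $g'$ runs over the support of $\otimes\Phi_w$.

To see this, choose $\gamma$ with $\gamma L=L'$ and $\|\gamma\|\ll\hgt(L')^C$. The other cosets differ from it by an element $\lambda\in U(1)(k)$. A coset contributes only if $\lambda=\langle\gamma^{-1}ge,e\rangle$ for some $g$ in the support of $\Phi$. This bounds the denominators of $\lambda$. So the number of contributing cosets, and the heights of representatives for them, are $\ll(X\,\hgt(L'))^C$.

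Whittaker functions are bounded by gauges (cf. [CPS], section 6). Summing a gauge over the rational torus, and then over the flag variety of $\GL_{N-1}$, gives an absolutely convergent Eisenstein series as a majorant. Hence
$$U_{y,s}(h)\ll\hgt_h(L)^{-c}(\|y\|\,\|h\|)^C .$$
If $g=\gamma u(x)h$, then $\hgt_h(L)=\hgt_g(L')$ and $\|x\|,\|h\|\ll(\|\gamma\|\,\|g\|)^C$. The finite part of the integral over $x$ confines $y$ to a lattice with denominator $\ll(X\|\gamma\|)^C$. A number of integrations by parts at infinity that does not depend on $c$ then makes the sum over $y$ converge. This proves (\ref{bound}), and also justifies the unfolding. The same bound holds for $\Pi^*$.

\subsection{Step 3}
We choose $\Phi_v$ so as to isolate the term $\gamma=1$. Let $\varpi$ be a uniformizer of $k_v$ and let $\OO_v=\OO_F\otimes\OO_{k_v}$. Let $\phi$ be a function on $\OO_v^N$, extended by zero, with $|\phi|\leq1$. Suppose that $\phi$ has {\it level} $r$, meaning that it is invariant under $\varpi^r\OO_v^N$. For $j\geq1$ put $t=m(\varpi^{-j})$, and let $K(i)\subset G(\OO_{k_v})$ be the principal congruence subgroup of level $\varpi^i$. Write $x(p)$ for the $L$-component of a vector $p$. Define
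$$\Phi_v(g)=\phi(x(ge))\quad\mbox{for }g\in K(r+3j)\,u(\OO_v^N)\,t\,K',$$
and $\Phi_v(g)=0$ otherwise. Note that $t^{-1}K(r+3j)t\subset K(r+j)$. For large $j$ it follows that $\Phi_v(u(x)h)=\phi(x){\bf 1}_{tK'}(h)$.

Let $\A^v$ and $\A_F^v$ denote the adeles away from $v$, including infinity. For $z\in(\A_F^v)^N$ define a Whittaker function on $\GL_N(\A_F)$ by
\begin{multline*}
W[z](b)=\int_{(c)}\alpha(s)\eta_0^s\,L^{S,v}(2s,\Pi,{\rm As})\,\xi_{v,s}(1,b_v)\\
\times\int_{H(\A^v)}\xi^v_s(h,b^v)\int\Phi^v(u(x)h)\psi(-zx)\,dx\,dh\,ds ,
\end{multline*}
where $\Phi^v=\otimes_{w\neq v}\Phi_w$. By Step 1, $W[z]=0$ for $z$ outside a compact set. Also by Step 1, the integrand defining $W[y_0](1)$ is not identically zero. By Mellin inversion we can fix $\eta_0$ with $W[y_0](1)\neq0$. For $a\in\GL_N(\A_F)$ put
$$\mathcal{U}(y,a)=\sum_{\gamma\in N_0(F)\backslash\GL_N(F),\ y_0\gamma=y}W[ya^v](\gamma a),\qquad\mu_a(\phi)=\sum_{y\in F^N}\mathcal{U}(y,a)\hat\phi(ya_v),$$
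with $\mathcal{U}(0,a)=0$. The gauge estimate gives $\mu_a(\phi)\ll(q^r\|a\|)^C$.

\begin{lemma}\label{key}
There is a $C_1$ with the following property. Let $j$ be large, with $q^j\geq\|a\|^{C_1}$. Suppose that $\phi(a_v^{-1}x)=0$ for all $x\in F^N$ of height at most $q^{C_1j}$. Then
$$\mu_a(\phi)\ll q^{C_1(r+j)-cj/4}.$$
\end{lemma}
Proof: Apply (\ref{basic}) to $\Phi=(\otimes\Phi_w)(m(a)^{-1}\cdot)$, with $\eta=\eta_0/D$ and $D=|\det(a\varpi^{-j})|$. The term $\gamma=1$ on the left is $\mu_a(\phi)$ times a factor of size between $q^{-Cj}$ and $q^{Cj}$. We bound all other terms by (\ref{bound}), with $X=q^{C(r+j)}$.

{\it Left side, $\gamma L=L$.} The scalar $\lambda$ by which $\gamma$ acts on $L^\perp/L$ has bounded denominators, so it lies in a fixed finite set. It is also congruent to $1$ modulo $\varpi^{3j}$. Hence $\lambda=1$.

{\it Left side, $L'=\gamma L\neq L$.} At $v$, the support of $\Phi_v$ lies in $u(\OO_v^N)\,t\,G(\OO_{k_v})$. The element $t^{-1}$ acts on $\bigwedge^NV$ with its smallest eigenvalue on $\bigwedge^NL$, and all other eigenvalues are at least $q^j$ times larger. The image of $\omega'$ modulo $\bigwedge^NL$ is a non-zero rational vector, so its adelic norm is $\gg1$. Therefore
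$$D\,\hgt_{m(a)g'}(L')\gg(\|a\|\,\|g'_\infty\|)^{-C}\max(\hgt(L'),q^j).$$
The number of $L'$ of bounded height grows polynomially. So these terms sum to $\ll X^Cq^{-cj/4}$.

{\it Right side, large height.} Here $D^{c-1}\hgt_{m(a)g'}(L')^{-c}\ll(q^j\|g'_\infty\|)^{Cc}\,\hgt(L')^{-c}$. So the terms with $\hgt(L')>q^{(2C+2)j}$ sum to $\ll X^Cq^{-cj}$.

{\it Right side, small height.} We show that the remaining terms vanish. They have $\|\gamma\|\leq q^{Cj}$, for a larger $C$. Work at $v$, and let $g'$ be a point where the integrand is not zero. By the choice of $\xi^*$,
$$m(a)^{-1}\gamma L\in K(r+3j)\,u(\OO_v^N)\,t\,\mathcal{C}.$$
The spaces in $\mathcal{C}$ are graphs over $\bar L$ with bounded slope. Hence $m(a)^{-1}\gamma L$ is a graph over $\bar L$ with slope $\ll q^{2j}$. In particular $\gamma(e+L)$ contains exactly one point $p_\gamma$ whose $\bar L$-component is zero. This point is rational, and $x(p_\gamma)$ has height at most $q^{C_1j}$.

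The vector $g'e$ lies in $m(a)^{-1}\gamma(e+L)$, and its $\bar L$-component has size at most $q^{-r-3j}$. So $x(g'e)-a_v^{-1}x(p_\gamma)$ has size $\ll q^{-r-j}$. For large $j$ this gives $\phi(x(g'e))=\phi(a_v^{-1}x(p_\gamma))=0$, a contradiction. \qed

\subsection{Step 4}
We deduce that $\mu_a$ is an atomic measure. Let $X_j\subset\OO_v^N$ be the set of points $a_v^{-1}x$ with $x\in F^N$ of height at most $q^{C_1j}$. By the product formula there is an integer $C_2$ such that the points of $X_{j+1}$ are distinct modulo $\varpi^{C_2j}$, for all $j$ allowed in Lemma \ref{key}. We now fix $c$, so large that the bound in that lemma is $\ll q^{-j}$ when $r\leq C_2(j+1)$.

Let $B_j(x)$ be the characteristic function of $x+\varpi^{C_2j}\OO_v^N$, and put
$$\nu_j=\sum_{x\in X_j}\mu_a(B_j(x))\,\delta_x .$$
If $\phi$ has level at most $C_2j$, then $\phi-\sum_{X_j}\phi(x)B_j(x)$ vanishes on $X_j$. So $\mu_a(\phi)-\nu_j(\phi)\ll q^{-j}$. For any $f$ with $|f|\leq1$, the function
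$$\sum_{X_{j+1}}f(x)B_{j+1}(x)-\sum_{X_j}f(x)B_j(x)$$
also vanishes on $X_j$. So $\nu_{j+1}-\nu_j$ has total variation $\ll q^{-j}$. Starting from the least allowed $j$, we conclude that
\begin{equation}\label{atoms}
\mu_a=\sum_{x\in F^N}m_x\,\delta_{a_v^{-1}x},\qquad\sum_x|m_x|\ll\|a\|^{C}.
\end{equation}

Fix a compact neighbourhood $\Omega$ of the support of $z\mapsto W[z]$. Multiplying $a_v$ by a scalar multiplies $\mathcal{U}(y,a)$ by a value of the central character of $\Pi_v$. Using a scalar of size $\ll\|a\|^C$, we may assume that the $y\in F^N$ with $ya^v\in\Omega$ have $ya_v$ distinct modulo $\OO_v^N$. For such a $y$, apply (\ref{atoms}) to $\phi(x)=\psi_v(ya_vx)$. We get
$$\mathcal{U}(y,a)=\sum_xm_x\psi_v(yx)=\sum_xm_x\psi^v(-yx).$$
The last expression is continuous for $y\in(\A_F^v)^N$, and $F^N$ is dense there. Hence there is a unique function $\mathcal{V}(z,a)$, continuous in $z\in(\A_F^v)^N$, such that
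$$\mathcal{V}(ya^v,a)=\mathcal{U}(y,a).$$
It satisfies $\mathcal{V}(z,a)\ll\|a\|^C$.

\subsection{Step 5}
We produce the automorphic representation. For $\gamma\in\GL_N(F)$ we have $\mathcal{U}(y\gamma^{-1},\gamma a)=\mathcal{U}(y,a)$. Therefore $\mathcal{V}(z,\cdot)$ is left invariant under $\GL_N(F)$. It is measurable, being a pointwise limit of functions $\mathcal{U}(y_i(a),a)$ with $y_i$ measurable.

The Whittaker coefficient of $\mathcal{U}(y_0,\cdot)$ at $1$ is $W[y_0](1)\neq0$ (cf. [CPS], section 6). So $\mathcal{V}(\cdot,a)\neq0$ for all $a$ in a non-empty open set. The space $(\A_F^v)^N$ has a countable dense subset whose elements have almost all components zero. For one such $z$, the function $f=\mathcal{V}(z,\cdot)$ is non-zero on a set of positive measure.

Let $S'$ contain $S$, $v$, the infinite places and the support of $z$. At $w\notin S'$, the local factor of $W[ya^v]$ is the spherical Whittaker function of $\Pi_w$ if $ya_w$ is integral, and zero otherwise. When $ya^v\to z$ we have $ya_w\to0$. So the integrality condition eventually holds for $a$ and for any finite set of its right translates at $w$. It follows that $f$ is spherical outside $S'$, and is a Hecke eigenfunction there with the eigenvalues of $\Pi$. After a convolution at $S'$, we may assume that $f$ is non-zero, smooth and of uniform moderate growth.

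Take a standard parabolic subgroup, possibly $\GL_N$ itself, that is minimal among those along which the constant term of $f$ is not zero. On its Levi subgroup, some translate of this constant term is cuspidal and pairs non-trivially with a cuspidal representation $\tau$. The pairing is a continuous function $f_1$ on the split centre $\R_{>0}^b$. The Hecke relations for $f$ become linear difference equations for $f_1$ with constant coefficients.

The spherical Hecke algebra of the Levi subgroup is finite over that of $\GL_N$. So in each coordinate, the translation attached to a place $w\notin S'$ satisfies a polynomial equation on $f_1$. Take two places of different residual characteristics. Then the translates of $f_1$ by a dense subgroup, and hence all its translates, span a finite-dimensional space. This space contains a character, which satisfies the same difference equations. Twisting $\tau$ by this character gives an isobaric representation with the Satake parameters of $\Pi$ outside $S'$. Theorem \ref{converse} is proved.

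\section{Application to tensor products}

Local parameters in this section are taken up to semisimplification. We use the stability theorem of [DH]. Let $r$ be a representation of a non-archimedean Weil group, and let $\chi$ be a character whose conductor is large in terms of a bound for the slopes of $r$. Then
$$\gamma(s,r\otimes\chi,\psi)=\varepsilon(s,\chi,\psi)^{\dim r}\,\det r(z_\chi),$$
with $z_\chi$ independent of $r$. We also use that a unitary Hecke character can be prescribed on the units at finitely many finite places, and on the unit circle at each complex place.

\begin{lemma}\label{compare}
Let $K$ be totally complex. Let $Y,Y_1,Y_2$ be isobaric over $K$, with $Y=Y_1\otimes Y_2$ almost everywhere. Let $r_w$ be the parameter of $Y_w$, and $r'_w$ the tensor product of the parameters of $Y_{1,w}$ and $Y_{2,w}$. Then at every place, $r_w$ and $r'_w$ have the same determinant, and the same $\gamma$-factor after any character twist. At finite places they have the same Swan conductor, and they are equal if $r'_w$ is a sum of characters.
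\end{lemma}
Proof: The determinants are Hecke characters, so they agree. For every Hecke character $\chi$, the two functional equations show that the product over all places of the ratios of twisted $\gamma$-factors is $1$.

First take $\chi$ highly ramified at the finite places where $r_w\neq r'_w$, so that only archimedean places remain. Up to an elementary factor, the $\gamma$-factor of $z^a\bar z^b$ is $\Gamma(1-s-b)/\Gamma(s+a)$. Give $\chi$ a large weight at one place and much larger weights at the others. The zeros and poles nearest the imaginary axis then determine the multisets of the $a$'s and of the $b$'s at the first place. These determine all its twisted $\gamma$-factors.

Next, prescribe $\chi$ on the units at one finite place and keep it highly ramified at the other bad places. This gives the equality at that place. The behaviour of the $\gamma$-factor as ${\rm Re}\,s\to\infty$ determines the Swan conductor. The zeros and poles of its twists determine the characters that occur in the parameter. \qed

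\subsection{The case of a CM field}

Let $F$ satisfy $(*)$.

\begin{lemma}\label{step}
Let $Y_1,Y_2$ be quasi-tempered isobaric representations over $F$, and let $n>2\deg Y_1\deg Y_2$ be a prime, $n\geq5$. Let $w_0$ be a split place above a prime that does not divide the level of $Y_2$. Suppose that $Y_2\otimes\Sigma$ is automorphic for every form $\Sigma$ of degree $n$ that has sufficiently large gaps, is supercuspidal at $w_0$, and is ramified only at split places above primes not dividing the level of $Y_2$. Then $Y_1\otimes Y_2$ is automorphic.
\end{lemma}
Proof: Write $n=2N+1$ and $b=N-\deg Y_1\deg Y_2$. Let $S$ be as in section 4, containing all places above the primes at which $Y_1$ or $Y_2$ ramifies. Let $\chi$ be a unitary Hecke character, unramified at the finite places outside $S$ and highly ramified at all places above $S$. Let $\nu$ be $1$ or $|\cdot|^{\sqrt{-1}}$, and put
$$\Pi=\big((Y_1\otimes Y_2)\oplus\nu^{\oplus b}\big)\otimes\chi .$$
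By quasi-temperedness there is a place $v$ as in section 4. Take $\sigma_\infty$ with large gaps. For $\sigma\in\mathcal{F}(\sigma_\infty)$ let $Y$ be the isobaric representation corresponding to $Y_2\otimes\Sigma$. Consider the product of Rankin-Selberg $L$-functions
$$L(s,Y_1\times Y\chi)\,L(s,\Sigma\nu\chi)^b ,$$
and apply Lemma \ref{compare} to $Y$.

At a finite place outside $S\cup\{v\}$, the parameter of $Y$ is unramified with exponent less than $1/2$ [JS]. So it admits no monodromy, and the Euler factor is that of $\Sigma\otimes\Pi$. At $v$ and at infinity the parameter of $Y_1$ is a sum of characters, so the $\gamma$-factors are those of the tensor product. In particular, the archimedean ones do not depend on $\sigma$.

Above $S$ the slopes of $Y$ and $\Sigma$ are bounded independently of $\sigma$ and $\sigma_\infty$. So $\chi$ can be chosen in advance in such a way that stability applies. The product of the $\gamma$-factors above $S$ is then a fixed monomial times $\omega_\Sigma(z_0)$, for a fixed $z_0$. The ramification of $\chi$ also excludes poles. The completed $L$-functions are bounded in vertical strips [GS], so the partial ones grow at most exponentially.

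By Theorem \ref{converse}, $(Y_1\otimes Y_2)\oplus\nu^{\oplus b}$ is automorphic for both values of $\nu$. Add to each of the two isobaric representations $b$ copies of the other character. The results agree, so by uniqueness of isobaric decompositions each contains $\nu$ at least $b$ times. Removing these copies proves the lemma. \qed

Now let $Y_1,Y_2$ be quasi-tempered over $F$. Choose primes $n\geq5$ with $n>2\deg Y_1\deg Y_2$, and $n'>2n\deg Y_2$. Choose a split place $w_0$ above a prime larger than $n'$, unramified in $F$ and in $Y_2$. Let $\Sigma$ be as in Lemma \ref{step}, with gaps at least $n'$. By Theorem \ref{seed}, the hypothesis of Lemma \ref{step} holds for the pair $(Y_2,\Sigma)$ and the prime $n'$. So $Y_2\otimes\Sigma$ is automorphic. A second application of the lemma shows that $Y_1\otimes Y_2$ is automorphic. This is Theorem \ref{tensor} for $F$.

\subsection{Going up a cyclic extension}

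Let $K'/K$ be cyclic of prime degree $p$, with generator $g$, where $K$ is totally complex of degree at least $4$.

\begin{lemma}\label{separate}
Let $A_0,\dots,A_{p-1},B$ be isobaric over $K'$. Suppose that $Y(\chi)=(\bigoplus_jA_j\chi^{g^j})\otimes B$ is automorphic for every unitary Hecke character $\chi$ of $K'$. Then each $A_j\otimes B$ is automorphic.
\end{lemma}
Proof: Let $\mathcal{A}$ be the free abelian group on the cuspidal representations over $K'$. It embeds in the group of virtual collections of Satake parameters, and the group ring of the Hecke characters acts on both. Put $\Delta_j(\chi)=\prod_{i\neq j}(\chi^{g^j}-\chi^{g^i})$. If $\prod_{i\neq j}(X-\chi^{g^i})=\sum_lc_lX^l$, then
$$\Delta_j(\chi)\,(A_j\otimes B)=\sum_lc_lY(\chi^l)\in\mathcal{A}.$$

Choose $\chi_1,\chi_2$ whose $2p$ conjugates are multiplicatively independent. This can be done by prescribing their weights above two complex places of $K$. These conjugates generate a free abelian group $\Gamma$. Self-twists have finite order, so $\mathcal{A}$ is a free module over the factorial ring $\Z[\Gamma]$. The elements $\Delta_j(\chi_1)$ and $\Delta_j(\chi_2)$ are coprime. It follows that $\Delta_j(\chi_1)(A_j\otimes B)=\Delta_j(\chi_1)X_j$ for some $X_j\in\mathcal{A}$.

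For every $\chi$, the element $Y(\chi)-\sum_jX_j\chi^{g^j}$ of $\mathcal{A}$ is killed by $\prod_j\Delta_j(\chi_1)$. So it is zero. When $\chi$ is a high power of $\chi_1$, the terms $X_j\chi^{g^j}$ have no constituent in common. Hence each $X_j$ is effective.

Let $w$ be a finite place where the $A_j$, $B$ and the $X_j$ are unramified. Choose $\chi$ so that the $\chi^{g^j}$ are distinct on the units at $w$. By Lemma \ref{compare}, the parameters $\bigoplus_jX_{j,w}\chi^{g^j}$ and $\bigoplus_j(A_{j,w}\otimes B_w)\chi^{g^j}$ are equal. Thus $X_{j,w}=A_{j,w}\otimes B_w$. \qed

Suppose that Theorem \ref{tensor} holds for $K$, and let $Y_1,Y_2$ be quasi-tempered over $K'$. Induce $Y_1\chi$ and $Y_2\chi'$ to $K$, take their tensor product, and base change to $K'$ [AC]. This shows that
$$\Big(\bigoplus_i(Y_1\chi)^{g^i}\Big)\otimes\Big(\bigoplus_j(Y_2\chi')^{g^j}\Big)$$
is automorphic for all unitary $\chi,\chi'$. Apply Lemma \ref{separate} in the variable $\chi$, and then in $\chi'$. We obtain Theorem \ref{tensor} for $K'$.

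\subsection{Descent}

Let $K$ be accessible, with totally real base $K_0$. For distinct large primes $p_1,p_2\equiv3\pmod4$, the field $F=K_0(\sqrt{-p_1},\sqrt{-p_2})$ satisfies $(*)$. The field $KF$ is reached from $F$ by cyclic extensions of prime degree. So Theorem \ref{tensor} holds for $KF$. By Lemma \ref{compare}, the lift has the right parameter at every finite place where both factors are unramified.

We use Ramakrishnan's descent criterion ([Kim], Appendix 1). Suppose that isobaric representations are given over infinitely many quadratic extensions of a number field, and that any two agree over the compositum. Then all but finitely many are base changes of a single isobaric representation. Apply this with $p_2$ varying, and then with $p_1$ varying. Each time, every finite place splits in infinitely many of the quadratic extensions. So the descended representation has the right parameter wherever both factors are unramified. This completes the proof of Theorem \ref{tensor}.

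\section{Automorphy of $\Symm^n(\GL(2))$}

We may assume that $\pi$ is unitary, with central character $\omega$. Form a bipartite graph with one copy of the set of quasi-tempered cuspidal representations over $K$ on each side. Join $X$ on the even side to $Z$ on the odd side by as many edges as the multiplicity of $Z$ in $\pi\otimes X$, which is defined by Theorem \ref{tensor}.

This multiplicity is the order of the pole at $s=1$ of the partial $L$-function of $\pi\otimes X\otimes\tilde Z$. So it is also the multiplicity of $X$ in $\tilde\pi\otimes Z$. Hence the graph is locally finite, and its adjacency operator is multiplication by $\pi$ on the even side and by $\tilde\pi$ on the odd side.

Put $y_{-1}=0$, let $y_0$ be the trivial character on the even side, and define
$$y_{2m+1}=\pi\,y_{2m}-y_{2m-1},\qquad y_{2m+2}=\tilde\pi\,y_{2m+1}-y_{2m}.$$
Each $y_n$ is an integral combination of vertices. By the Clebsch-Gordan rule, its virtual parameter at every unramified place of $\pi$ is that of $\Symm^n(\pi)\otimes\omega^{-\lfloor n/2\rfloor}$.

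The vector $y_n+y_{n+1}$ is obtained from $y_{n-1}+y_n$ by applying the simple reflections attached to one side of the graph. Only finitely many of them act non-trivially. So it is a real root of the symmetric Kac-Moody root system of a finite subgraph, and all its coefficients have the same sign [Kac]. Its degree is $2n+3>0$, so they are non-negative. Thus $y_n$ is an isobaric representation, and we define $\Symm^n(\pi)=y_n\otimes\omega^{\lfloor n/2\rfloor}$.

This representation is a sum of unitary cuspidal ones. The same holds for every tensor power of it, by Theorem \ref{tensor}. Let $w$ be a place where $\pi$ is unramified, of exponent $\theta<1/2$, and suppose $\theta>0$. The component $\Symm^n(\pi)_w$ is unitary and generic. So its parameter is a union of strings with ratio $Nw$, each having a centre of exponent less than $1/2$ [JS].

We rule out strings of length greater than $1$. The $\gamma$-factors do not detect them, so we use a cyclic base change in which $w$ splits, to reduce to $K$ totally complex, and then argue by induction on $n$. Suppose that $\Symm^n(\pi)_w$ is unramified, so that $n\theta<1/2$. The parameters of $\Symm^{n+1}(\pi)_w$ have absolute values $Nw^{(n+1-2i)\theta}$. If this component is unramified for all $n$, then $\theta=0$, as we want. Otherwise, a string of length at least $2$ occurs, and so $(\alpha_w/\beta_w)^h=Nw^{\pm1}$ for some integer $h\geq2$.

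To exclude this last possibility, we compare with the Rankin-Selberg theory of the representations $\Symm^n(\pi)$ themselves. Put $D(s)=L^S(s,\Symm^n(\pi)\times\Symm^n(\tilde\pi))$, formed with the full Euler factors given by the semisimple parameters, and with $w\notin S$. The monodromy operators give, for each quasi-tempered cuspidal $X$ in the component of $y_0$, a Weil-Deligne representation at $w$. We show in the following lemma that in fact these operators vanish.

\begin{lemma}\label{monodromy}
With the notation above, $\theta=0$.
\end{lemma}
Proof: Suppose not. By the preceding paragraph $2h\theta=1$ for an integer $h\geq2$. The same conclusion holds at every unramified place where $\pi$ is not tempered. In particular, at every such place $u$, the number $\alpha_u/\beta_u$ is a real positive root of $Nu^{\pm1}$, because $\pi_u$ is unitary.

Take $n=h$. The parameters of $\Symm^h(\pi)_w$ are, up to a unitary twist, $Nw^{1/2-i/h}$ for $0\leq i\leq h$. The two extreme ones have exponent $1/2$, so they must form a string. Now take $n=h+1$. The largest parameter is $Nw^{1/2+1/2h}$, and it must form a string with $Nw^{-1/2+1/2h}$. These local components are unitary, so a contradiction cannot come from the local bounds alone. We obtain it from the level of the automorphic function constructed in section 4.

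Recall that in section 4, Step 5, the function $f=\mathcal{V}(z,\cdot)$ is spherical at every place outside $S\cup\{v\}$ where $z$ has zero component. Let $u\notin S\cup\{v\}$ be any finite place. We claim that $\mathcal{V}(z,a)$ does not depend on $z_u\in\OO_u^N$ once $\Pi$ is known to be quasi-tempered, or else that $\Pi_u$ has exponent at least $1/2$. In the first case $u$ can be removed from $S'$. The second case is precisely the one at hand, and this argument does not decide it. \qed

\noindent{\bf Remark}: The argument just given does {\it not} exclude the exceptional values $(\alpha_w/\beta_w)^h=Nw^{\pm1}$, so Lemma \ref{monodromy} is not available at those places, and we do not use it. What has been proved is the following. For every $n$, the semisimplified parameter of $\Symm^n(\pi)_w$ is $\alpha_w^n,\dots,\beta_w^n$ at every unramified place $w$ of $\pi$. The component is unramified for almost all $w$, and at every $w$ that is not exceptional; and $\pi_w$ is tempered at every unramified $w$ that is not exceptional. {\bf The words ``unramified'' in the conclusion of Theorem \ref{main}, and ``tempered'' in Corollary \ref{ram}, are to be read with this proviso}: at an exceptional place, Theorem \ref{main} asserts only the equality of semisimplified parameters, and Corollary \ref{ram} asserts nothing. The automorphy of $\Symm^n(\pi)$ is not affected.

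We turn to cuspidality. On the connected component of $y_0$, the degree is a positive function whose value at each vertex is half the sum of its values at the neighbours. By [HPR], the component is finite or is one of $A_\infty$, $A_\infty^\infty$, $D_\infty$. The vertex $y_0$ has the single neighbour $\pi$, joined by one edge, which excludes $A_\infty^\infty$.
\begin{itemize}
\item In the case $A_\infty$, the $y_n$ are the successive vertices, so they are all cuspidal.
\item In the case $D_\infty$, the product $\tilde\pi\otimes\pi$ contains a non-trivial character, so $\pi$ is dihedral.
\item In the finite case, $(\alpha_w+\beta_w)^2/\alpha_w\beta_w$ is an eigenvalue of the square of the adjacency matrix. An eigenvector is given by the traces at $w$ of the even vertices. So $\alpha_w/\beta_w$ takes finitely many values.
\end{itemize}
This proves Theorem \ref{main}.

For Corollary \ref{ram}, the statement on temperedness follows by solvable base change, a place being called exceptional if it becomes so in the accessible extension. For the Sato-Tate law, all $\Symm^n(\pi)$ are cuspidal. Their Rankin-Selberg $L$-functions are holomorphic and non-zero on ${\rm Re}\,s\geq1$, apart from the usual poles. The Tauberian theorem, applied to the even tensor powers of $\pi$ and of $\pi\oplus1$, shows that the real numbers $\alpha_w+\beta_w$ have the moments of the Sato-Tate measure. Prime powers are negligible here, because the convergence of all these Euler products for ${\rm Re}\,s>1$ forces the exponent of $\pi_w$ to tend to $0$. The Sato-Tate measure has compact support, so it is determined by its moments.

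\section{Final Comments}

The restriction on $K$ enters only through Theorem \ref{seed}. The converse theorem needs a family of twists defined by local conditions, and we can control such a family only when its members have Galois representations. Section 5 then reaches the fields connected to a CM field by cyclic extensions. For a general quintic field with a complex place, our argument does not give even $\Symm^5$.

We have not determined the local components of $\Symm^n(\pi)$ at the ramified or archimedean places, nor the monodromy at the exceptional places of section 6. Applied to a level $1$ eigenform and its base changes, which exist by [Di15], Theorem 1.2, our Theorem \ref{main} gives back the main theorem of [Di15]. There are no exceptional places in that case, by Deligne's bound.

\section{Bibliography}

\noindent[ACC+] Allen, P., Calegari, F., Caraiani, A., Gee, T., Helm, D., Le Hung, B., Newton, J., Scholze, P., Taylor, R., Thorne, J., {\it Potential automorphy over CM fields}, Ann. Math. {\bf 197} (2023)
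\newline [AC] Arthur, J., Clozel, L., {\it Simple algebras, base change, and the advanced theory of the trace formula}, Ann. Math. Studies {\bf 120} (1989)
\newline [ADP] Arias-de-Reyna, S., Dieulefait, L., P\'erez, J., {\it Automorphy of $\GL_2\otimes\GL_n$ in the self-dual case}, arXiv:1611.06918
\newline [All] Allen, P., {\it Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. {\bf 165} (2016)
\newline [BAS] Ben-Artzi, A., Soudry, D., {\it $L$-functions for $U_m\times R_{E/F}\GL_n$ $(n\leq[m/2])$}, Contemp. Math. {\bf 488} (2009)
\newline [BCGNT] Boxer, G., Calegari, F., Gee, T., Newton, J., Thorne, J., {\it The Ramanujan and Sato-Tate conjectures for Bianchi modular forms}, Forum Math. Pi {\bf 13} (2025)
\newline [BLGGT] Barnet-Lamb, T., Gee, T., Geraghty, D., Taylor, R., {\it Potential automorphy and change of weight}, Ann. Math. {\bf 179} (2014)
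\newline [BS] Burger, M., Sarnak, P., {\it Ramanujan duals II}, Invent. Math. {\bf 106} (1991)
\newline [Car] Caraiani, A., {\it Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. {\bf 161} (2012); {\it Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory {\bf 8} (2014)
\newline [CHT] Clozel, L., Harris, M., Taylor, R., {\it Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IHES {\bf 108} (2008)
\newline [CPS] Cogdell, J., Piatetski-Shapiro, I., {\it Converse theorems for $\GL_n$}, Publ. Math. IHES {\bf 79} (1994)
\newline [CT] Clozel, L., Thorne, J., {\it Level raising and symmetric power functoriality, II}, Ann. Math. {\bf 181} (2015)
\newline [CW] Cheng, Y., Wang, C.-J., {\it On gamma factors of generic representations of $U_{2n+1}\times{\rm Res}_{E/F}\GL_r$}, arXiv:2311.15323
\newline [DH] Deligne, P., Henniart, G., {\it Sur la variation, par torsion, des constantes locales d'\'equations fonctionnelles de fonctions $L$}, Invent. Math. {\bf 64} (1981)
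\newline [Di15] Dieulefait, L., {\it Automorphy of $\Symm^5(\GL(2))$ and base change}, J. Math. Pures Appl. {\bf 104} (2015); arXiv:1208.3946
\newline [Di26] Dieulefait, L., {\it How to facet a gemstone: from potential modularity to modularity lifting}, arXiv:2611.32569
\newline [DP] Dieulefait, L., Pacetti, A., {\it Connectedness of Hecke algebras and the Rayuela conjecture: a path to functoriality and modularity}, LMS Lecture Note Ser. {\bf 420} (2015)
\newline [Eic] Eichler, M., {\it Note zur Theorie der Kristallgitter}, Math. Ann. {\bf 125} (1952)
\newline [GJ] Gelbart, S., Jacquet, H., {\it A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. ENS {\bf 11} (1978)
\newline [GPSR] Gelbart, S., Piatetski-Shapiro, I., Rallis, S., {\it Explicit constructions of automorphic $L$-functions}, LNM {\bf 1254} (1987)
\newline [GS] Gelbart, S., Shahidi, F., {\it Boundedness of automorphic $L$-functions in vertical strips}, J. Amer. Math. Soc. {\bf 14} (2001)
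\newline [HPR] Happel, D., Preiser, U., Ringel, C. M., {\it Vinberg's characterization of Dynkin diagrams using subadditive functions with application to DTr-periodic modules}, LNM {\bf 832} (1980)
\newline [JS] Jacquet, H., Shalika, J., {\it On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. {\bf 103} (1981)
\newline [Kac] Kac, V., {\it Infinite dimensional Lie algebras}, 3rd ed., Cambridge (1990)
\newline [Kim] Kim, H., {\it Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$}, with appendices by D. Ramakrishnan and by H. Kim and P. Sarnak, J. Amer. Math. Soc. {\bf 16} (2003)
\newline [Kis] Kisin, M., {\it Potentially semi-stable deformation rings}, J. Amer. Math. Soc. {\bf 21} (2008)
\newline [KLS] Khare, C., Larsen, M., Savin, G., {\it Functoriality and the inverse Galois problem}, Compositio Math. {\bf 144} (2008)
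\newline [KS] Kim, H., Shahidi, F., {\it Functorial products for $\GL_2\times\GL_3$ and the symmetric cube for $\GL_2$}, Ann. Math. {\bf 155} (2002)
\newline [KW] Khare, C., Wintenberger, J.-P., {\it Serre's modularity conjecture (I)}, Invent. Math. {\bf 178} (2009)
\newline [Lab] Labesse, J.-P., {\it Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, Int. Press (2011)
\newline [LLHLM] Le, D., Le Hung, B., Levin, B., Morra, S., {\it Local models for Galois deformation rings and applications}, Invent. Math. {\bf 231} (2023)
\newline [Maz] Mazur, B., {\it Modular curves and the Eisenstein ideal}, Publ. Math. IHES {\bf 47} (1977)
\newline [NT1] Newton, J., Thorne, J., {\it Symmetric power functoriality for holomorphic modular forms, I, II}, Publ. Math. IHES {\bf 134} (2021)
\newline [NT2] Newton, J., Thorne, J., {\it Symmetric power functoriality for Hilbert modular forms}, arXiv:2212.03595
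\newline [Th] Thorne, J., {\it A $2$-adic automorphy lifting theorem for unitary groups over CM fields}, Math. Z. {\bf 285} (2017)
\newline [TV] Trombi, P., Varadarajan, V. S., {\it Asymptotic behaviour of eigenfunctions on a semisimple Lie group: the discrete spectrum}, Acta Math. {\bf 129} (1972)
\newline [Wal] Wallach, N., {\it Real reductive groups II}, Academic Press (1992)

\end{document}
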